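\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[letterpaper]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{pro}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{re}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
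\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\md}{\operatorname{-mod}}
\newcommand{\wh}{\widehat}

\begin{document}

\title{BRST complexes and Feigin--Fuchs duality for all nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fg$ be a simple Lie algebra, $f$ any nilpotent element, and $\kappa$ any level. We prove that the categories of smooth modules for the affine $\cW$-algebras of $(\fg,f)$ at levels $\kappa$ and $-\kappa+2\kappa_c$ are dual. For principal $f$ this is a theorem of Dhillon. We show moreover that the pairing is computed by a BRST complex, as predicted in the string theory literature.

More generally, every vertex algebra freely generated by finitely many even fields of weight at least one has a unique BRST partner, and BRST cohomology is a perfect pairing between their categories of modules. As applications, we obtain a duality for Verma modules and a Skryabin equivalence for every nilpotent orbit.
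\end{abstract}

\maketitle

\section{Introduction}

The representation theory of the Virasoro algebra has a symmetry exchanging the central charges $c$ and $26-c$. Feigin and Fuchs found it in their study of Verma modules \cite{FF}. Its source is the BRST complex, or semi-infinite cohomology \cite{Fe}, which pairs modules of these two central charges.

For a general $\cW$-algebra the operator product expansions are nonlinear, and the Lie algebra formula for the BRST differential makes no sense. Thierry-Mieg nevertheless found a differential for $\cW_3$ at central charge $100$ \cite{TM}. Bershadsky--Lerche--Nemeschansky--Warner found one for a pair of $\cW_3$-algebras, and suggested that the same should be possible for every $\cW_n$ \cite{BLNW}. Further cases of small rank were settled by computation, and an approach through the reduction of $\mathfrak{sl}(n|n-1)$ was proposed in \cite{BLNW2}. We know of no proof of existence in general.

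Dhillon \cite{D} obtained the duality without a differential. Using Raskin's affine Skryabin theorem \cite{R}, he passed to Whittaker models in the duality for Kac--Moody representations \cite{AG}. This shows that the module categories of the principal $\cW$-algebras at complementary levels are dual. The argument is confined to the principal nilpotent, and it leaves open whether the pairing is compatible with Feigin--Frenkel duality or with the classical Virasoro complex.

In this paper we construct the differential and prove the duality for every nilpotent element and every level. Both turn out to be consequences of free generation alone. The only step which uses Lie theory is the identification of the dual algebra.

\section{Statement of Results}

We work over $\C$. Let $\fg$ be a simple Lie algebra and $f$ a nilpotent element, equipped with a good grading. Let $\cW_\kappa=\cW_\kappa(\fg,f)$ be the associated $\cW$-algebra at level $\kappa$. Write $\kappa_c$ for the critical level, and set $\kappa'=-\kappa+2\kappa_c$.

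\subsection{Categorical Feigin--Fuchs duality}
Let $\cW_\kappa\md$ be the renormalized derived category of smooth modules, cf.\ Definition \ref{d:cat}. For $f=0$ it is the category of Frenkel--Gaitsgory \cite{FG}, and for principal $f$ it is that of Raskin \cite{R}.

\begin{theo}\label{t:main}
For every $\fg$, $f$ and $\kappa$, there is a duality of cocomplete dg-categories
$$\cW_\kappa(\fg,f)\md^\vee\simeq\cW_{-\kappa+2\kappa_c}(\fg,f)\md.$$
Its pairing is the BRST complex \eqref{e:pair}.
\end{theo}

We deduce this from three more precise theorems. Call a vertex algebra $V$ \emph{positive} if it is freely generated by finitely many even fields $W^a$ of weights $\Delta_a\in\frac12\Z$ with $\Delta_a\geqslant1$. No conformal vector is required. Let $\Lambda$ be the fermionic ghost system with fields $b^a,c_a$ of weights $\Delta_a,1-\Delta_a$ and ghost numbers $-1,1$.

\begin{defn}\label{d:partner}
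A \emph{BRST partner} of $V$ is a positive vertex algebra $V'$, with free generators $W'^a$ of weights $\Delta_a$, together with an element $q$ of $A=V\otimes V'\otimes\Lambda$ of weight one and ghost number one, such that $q_{(0)}q\in\partial A$ and
$$q=\sum_a(W^a+W'^a)c_a+(\text{monomials with a derivative or with at least three fields}).$$
\end{defn}

The operator $Q=q_{(0)}$ then squares to zero on every $A$-module. So for a $V$-module $N$ and a $V'$-module $N'$ we have a complex
\begin{equation}\label{e:pair}
\langle N,N'\rangle:=(N\otimes N'\otimes\Lambda,\ Q).
\end{equation}

\begin{theo}\label{t:brst}
Every positive vertex algebra has a BRST partner. Given two partners $(V_1,q_1)$ and $(V_2,q_2)$, there is an isomorphism $V_1\simeq V_2$ under which $q_1$ and $q_2$ differ by an inner automorphism $\exp(y_{(0)})$ and a total derivative.
\end{theo}

\begin{theo}\label{t:dual}
If $(V',q)$ is a BRST partner of $V$, then \eqref{e:pair} induces a perfect pairing $V\md\otimes V'\md\to\operatorname{Vect}$.
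\end{theo}

\begin{theo}\label{t:w}
The BRST partner of $\cW_\kappa(\fg,f)$ is $\cW_{\kappa'}(\fg,f)$.
\end{theo}

Theorem \ref{t:main} is the combination of Theorems \ref{t:dual} and \ref{t:w}. To our knowledge it is new for all $f$ other than zero and the principal nilpotent, and the existence of $q$ in arbitrary rank is new in the principal case as well.

By uniqueness, the complex \eqref{e:pair} depends only on the graded vertex algebra $V$, up to natural isomorphism. For the Virasoro algebra it is therefore the classical complex, and for $\cW_3$ it is that of \cite{BLNW}. Likewise, any Feigin--Frenkel isomorphism of principal $\cW$-algebras induces an isomorphism between the algebras at the complementary levels which matches the two complexes. Thus our pairing has the two compatibilities asked for in \cite[\S5.3]{D}.

\subsection{Applications}
Theorem \ref{t:skry} identifies exhaustive subcategories of $\cW_\kappa$-modules with categories of Harish-Chandra modules for $\hat\fg_\kappa$, for every $f$. It also shows that Drinfeld--Sokolov reduction carries Kac--Moody semi-infinite cohomology to \eqref{e:pair}. Theorem \ref{t:verma} shows that the categories of Verma modules for $V$ and $V'$ are opposite to one another. Corollary \ref{c:crit} constructs the BRST operator of the critical $\cW$-string for every simple $\fg$.

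We do not treat superalgebras, nor the linkage principle for nonprincipal $f$. For principal $f$, we compare our pairing with that of \cite{D} only on each step of Raskin's filtration, cf.\ Remark \ref{r:compare}.

\subsection{Relation to earlier work}
Our main tool is the completion of a vertex algebra along a variant of Li's filtration \cite{Li2}. Theorem \ref{t:dec} is a chiral analogue of Losev's decomposition theorem for finite $\cW$-algebras \cite{Lo}. Related embeddings, using localization rather than completion, are known in special cases as inverse Hamiltonian reduction \cite{Ad}, \cite{BN}. The idea that Kac--Moody semi-infinite cohomology should contain the $\cW$-string goes back to work on $G/G$ models \cite{ASY}.

We construct $V'$ as a commutant, in imitation of chiral differential operators on a group \cite{AG2}. The Fock module in Section \ref{s:dual} plays the role of the semiregular bimodule \cite{V}. Deducing duality from a Shapiro lemma follows the treatment of Tate Lie algebras in \cite{D}. The subalgebras of Section \ref{s:app} are modeled on the subgroups used by M\oe glin--Waldspurger \cite{MW} and Raskin \cite{R}.

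\subsection{Organization of the Paper}
Section \ref{s:pre} introduces completions, and Section \ref{s:nf} proves two normal form results in them. Section \ref{s:brst} proves Theorems \ref{t:brst} and \ref{t:w}. Section \ref{s:mod} constructs the compact generators of $V\md$, and Section \ref{s:dual} proves Theorem \ref{t:dual}. Section \ref{s:app} contains the applications.

\section{Preliminaries}\label{s:pre}

\subsection{Conventions}
Vertex algebras are graded by weight $\Delta\in\frac12\Z$ and by ghost number, which determines parity. Homomorphisms preserve both gradings. Modules are smooth and need not have a weight grading. For homogeneous $u$ we write $u_n=u_{(n+\Delta(u)-1)}$, and call $n$ the \emph{index} of this mode. We will use the identities
\begin{align}
[u_{(m)},v_{(n)}]&=\sum_{j\geqslant0}\tbinom mj(u_{(j)}v)_{(m+n-j)},\label{e:comm}\\
(u_{(m)}v)_{(n)}&=\sum_{j\geqslant0}(-1)^j\tbinom mj\big(u_{(m-j)}v_{(n+j)}-(-1)^{m+|u||v|}v_{(m+n-j)}u_{(j)}\big).\label{e:iter}
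\end{align}

Let $E\subset U$ be a finite dimensional subspace with a homogeneous basis $u^a$. A \emph{letter} is a mode $u^a_{(n)}$, and a \emph{word} is a product of letters. Following \cite{DSK}, we say that $U$ is \emph{free on $E$} if the following hold.
\begin{enumerate}
\item The ordered words in the letters with $n<0$, with no odd letter repeated, give a basis of $U$ when applied to $\vac$. We call these the PBW monomials.
\item The $u^a$ can be given positive \emph{sizes} so that each $u^a_{(j)}u^b$, $j\geqslant0$, is a combination of PBW monomials of total size less than that of $u^au^b$.
\end{enumerate}
For positive algebras take the weights as sizes. For affine and free field algebras take all sizes to be one. Tensor products of free algebras are free.

To \emph{straighten} a word with respect to a total order on the letters, we transpose adjacent letters by \eqref{e:comm} and expand the commutators into words by \eqref{e:iter}. The new words have smaller size, so on any given vector the process terminates.

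For a space $E$ with a super skew-symmetric form $\omega$, let $S(E)$ be the free field algebra with $[u_\lambda v]=\omega(u,v)$. As a space with an operator $\partial$, it is the algebra of differential polynomials on $E$.

\subsection{The order filtration}
Let $U$ be free on $E$. Give the letter $u_{(n)}$ the \emph{order} $-2n-1$, and let $F^pU$ be the span of the PBW monomials of order at least $p$. So a monomial with $k$ fields and $l$ derivatives has order $k+2l$. Let $\omega(u,v)$ be the coefficient of $\vac$ in $u_{(0)}v$.

\begin{lemma}\label{l:filt}
We have $F^a{}_{(n)}F^b\subset F^{a+b-2n-2}$, and $\gr U=S(E)$.
\end{lemma}

\begin{proof}
By \eqref{e:iter}, if $y$ is a monomial of order $a$, then $y_{(n)}$ is a sum of words of order $a-2n-2$. Hence in \eqref{e:comm} a monomial of order $i$ in $u_{(j)}v$ contributes words whose order exceeds that of $u_{(m)}v_{(n)}$ by $i+2j$. Straightening therefore shows that a word of order $p$ sends $\vac$ into $F^p$, which gives the first claim. Only the terms with $i=j=0$ survive in $\gr U$, which gives the second.
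\end{proof}

We give $\lambda$ order two, so that $[F^a{}_\lambda F^b]\subset F^{a+b-2}$. The image of an element in $\gr U$ is its \emph{symbol}.

Let $\wh U$ be the completion of $U$, taken separately in each weight and ghost number. All products extend to $\wh U$ by continuity. Poles of infinite order may occur, but the sums in \eqref{e:comm}, \eqref{e:iter} and in skew-symmetry converge, since $U_{(n)}U\subset F^{-2n-2}$. So these identities continue to hold. Homomorphisms into $\wh U$ are required to be filtered. If $U$ has finite dimensional weight spaces, as does the algebra $A$ of Definition \ref{d:partner}, then $\wh U=U$.

Let $U'$ be another free algebra. We extend any graded linear map $\phi:E\to F^1\wh{U'}$ to $U$ by substituting into PBW monomials. Call $\phi$ \emph{$p$-accurate} if
$$[\phi(u)_\lambda\phi(v)]-\phi[u_\lambda v]\in F^p\qquad\text{for all }u,v\in E.$$

\begin{lemma}\label{l:acc}
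If $\phi$ is $p$-accurate, $y\in F^aU$ and $z\in F^bU$, then $\phi(y)_{(n)}\phi(z)-\phi(y_{(n)}z)$ lies in $F^{a+b-2n-2+p}$. In particular, a map which is $p$-accurate for all $p$ is a homomorphism.
\end{lemma}

\begin{proof}
For a word $X$ of order $r$, let $\phi(X)$ be obtained by replacing each generator by its image. We claim that $\phi(X)\vac\equiv\phi(X\vac)$ modulo $F^{r+p}$. This is clear for ordered words, if the letters with $n\geqslant0$ are ordered last. In general, straighten $X$ and $\phi(X)$ in parallel. Each transposition produces the same new words on both sides, up to an error in $F^{r+p}$, so the claim follows by induction on size. Now apply \eqref{e:iter}.
\end{proof}

We also need the following form of the Poincar\'e lemma.

\begin{lemma}\label{l:poin}
Let $(E,d)$ be the direct sum of a complex $H$ and an acyclic complex $T$. Extend $d$ to a derivation of differential polynomials. Then the differential ideal generated by $T$ has a contracting homotopy commuting with $\partial$. In particular, the inclusions $S(H)\to S(E)$ and $S(H)/\partial\to S(E)/\partial$ are quasi-isomorphisms.
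\end{lemma}

\begin{proof}
Extend a contraction $h$ of $T$ by zero on $H$, and then as a derivation commuting with $\partial$. The operator $[d,h]$ counts the number of factors from $T$.
\end{proof}

\subsection{The $\cW$-algebra}\label{ss:w}
Let $\fg=\bigoplus_{j\in\frac12\Z}\fg_j$ be a good grading for $f$, defined by $\operatorname{ad}x$. Thus $f\in\fg_{-1}$, the centralizer $\fg^f$ lies in $\fg_{\leqslant0}$, and $\dim\fg^f=\dim\fg_0+\dim\fg_{1/2}$. Put $\fn=\fg_{>0}$, and fix a nondegenerate invariant form $(\,|\,)$.

Grade the vacuum algebra $\VV_\kappa$ by giving $\fg_j$ weight $1-j$. We regard it as free on the shifted generators
$$\tilde u=u+(f|u)\vac,\qquad u\in\fg.$$
Then $\omega(\tilde u,\tilde v)=-(f|[u,v])$, which has radical $\fg^f$.

Let $\Lambda(\fn)$ be the ghost system of $\fn$. Let $S(\fg_{1/2})$ have generators $\Phi_u$ of weight $\frac12$, with $[\Phi_u{}_\lambda\Phi_v]=(f|[u,v])$, and put $\Phi_u=0$ for $u\in\fg_{\geqslant1}$. The algebra $C=\VV_\kappa\otimes\Lambda(\fn)\otimes S(\fg_{1/2})$ contains the element
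$$q_{DS}=\sum_\alpha(\tilde u_\alpha+\Phi_{u_\alpha})c_\alpha+(\text{cubic ghost term}),$$
where $u_\alpha$ is a homogeneous basis of $\fn$. It satisfies $[q_{DS}{}_\lambda q_{DS}]=0$, and $\cW_\kappa$ is the cohomology of $C$ with respect to its zero mode \cite{KRW}.

We use the following consequence of \cite[Theorem 4.1]{KW}. The algebra $\cW_\kappa$ lies in ghost number zero and is freely generated by classes $W^a$, indexed by a homogeneous basis $u^a$ of $\fg^f$. If $u^a\in\fg_{-j}$, then $W^a$ has weight $1+j$ and is represented by a cocycle congruent to $u^a$ modulo $F^2C$. In particular, $\cW_\kappa$ is positive. The automorphism $\exp(\pi i\operatorname{ad}x)$ identifies the $\cW$-algebras of $f$ and $-f$.

\section{Normal forms in completed vertex algebras}\label{s:nf}

The quotient $\wh U/\partial\wh U$ is a Lie superalgebra under $[y,z]=y_{(0)}z$. As $\partial$ kills only the constants in $\gr U$, this quotient is complete, with associated graded $\gr U/\partial\gr U$.

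A \emph{gauge transformation} is an automorphism $\exp(y_{(0)})$ of $\wh U$, where $y\in F^3$ has weight one and ghost number zero. These act trivially on $\gr U$. By the Campbell--Hausdorff formula they form a group, which is closed under infinite products with $y\to0$.

A \emph{charge} is an element $q\in F^2\wh U$ of weight one and ghost number one with $q_{(0)}q\in\partial\wh U$. Its symbol in $\gr^2U$ induces a differential $d$ on $E$, and $q_{(0)}$ acts on $\gr U$ as the corresponding derivation.

\subsection{Lifting homomorphisms}

\begin{pro}\label{p:lift}
Let $U,U'$ be free on $E,E'$, with $E$ of ghost number zero. Let $\phi_0:E\to E'$ be a graded map which preserves $\omega$ and induces an injection $E\to E'^*$. Write $E^\perp\subset E'$ for the orthogonal of its image.
\begin{enumerate}
\item There is a homomorphism $\phi:U\to\wh{U'}$ with symbol $\phi_0$.
\item Any two such homomorphisms differ by a gauge transformation.
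\item The commutant $Y$ of $\phi(U)$ has $\gr Y=S(E^\perp)$.
\item If $y_{(0)}$ kills $\phi(U)$, then $y\in Y+\partial\wh{U'}$.
\end{enumerate}
\end{pro}

\begin{proof}
Adjoin odd central generators $\xi_a$ of order one, dual to the $u^a$, and put
$$\cK=\gr U'\otimes S(\xi),\qquad d_\xi=\Big(\sum_a\phi_0(u^a)\xi_a\Big)_{(0)}.$$
Graded by the degree in $\xi$, the complexes $\cK$ and $\cK/\partial$ are the basic and reduced cochain complexes \cite{BKV} of the abelian conformal algebra $\C[\partial]E$ with coefficients in $\gr U'$. Concretely, $\cK^1$ consists of linear maps $E\to\gr U'[\lambda]$. The space $\cK^1/\partial$ consists of linear maps $E\to\gr U'$, and $\cK^2/\partial$ consists of maps $\nu_\lambda:E\otimes E\to\gr U'[\lambda]$ with $\nu_\lambda(u,v)=-\nu_{-\lambda-\partial}(v,u)$.

The differential $d_\xi$ maps $E'$ onto the span of the $\xi_a$, with kernel $E^\perp$. By Lemma \ref{l:poin}, both complexes are exact in positive degrees, and their zeroth cohomologies are $S(E^\perp)$ and $S(E^\perp)/\partial$.

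(1) The map $\phi_0$ is $1$-accurate. Suppose that $\phi$ is $p$-accurate, and let $\nu_\lambda(u,v)$ be the term of order $p$ in $[\phi(u)_\lambda\phi(v)]-\phi[u_\lambda v]$. Since $[u_\lambda v]-\omega(u,v)\in F^1$, Lemma \ref{l:acc} shows that $\nu$ is skew-symmetric, and that
$$[\phi(u)_\lambda[\phi(v)_\mu\phi(w)]]\equiv\phi[u_\lambda[v_\mu w]]+[\phi_0(u)_\lambda\nu_\mu(v,w)]\pmod{F^p}.$$
Comparing the Jacobi identities in $U$ and $\wh{U'}$ in order $p-1$ gives $d_\xi\nu=0$. So there is a graded map $\eta:E\to\gr^{p+1}U'$ with
$$\nu_\lambda(u,v)+[\phi_0(u)_\lambda\eta(v)]+[\eta(u)_\lambda\phi_0(v)]=0.$$
Adding a lift of $\eta$ to $\phi$ makes it $(p+1)$-accurate. Now pass to the limit.

(2) Suppose that two homomorphisms agree on $E$ modulo $F^{p+1}$, where $p\geqslant1$. The symbol of their difference is a cocycle in $\cK^1/\partial$. It thus has the form $u\mapsto y_{(0)}\phi_0(u)$ with $y\in\gr^{p+2}U'$ of weight one. Exponentiating a lift of $y$ improves the agreement by one order.

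(3) Clearly $\gr Y\subset S(E^\perp)$. Let $z\in F^a$ have symbol in $S(E^\perp)$, and suppose that $[\phi(u)_\lambda z]\in F^{a-1+p}$ for all $u\in E$. This holds for $p=1$. By \eqref{e:iter}, we have $[\phi(w)_\lambda z]\in F^{a-1+p}$ for all $w\in U$. The Jacobi identity in order $a-2+p$ now says that the symbol of $u\mapsto[\phi(u)_\lambda z]$ is a cocycle in $\cK^1$. Correcting $z$ by an element of $F^{a+p}$ therefore increases $p$, and in the limit $z\in Y$.

(4) The symbol of $y$ is a cocycle in $\cK^0/\partial$, so it lies in $\gr Y+\partial\gr U'$. Subtract a lift and iterate.
\end{proof}

If $E^\perp$ has ghost number zero and weights at least one, then $Y$ has finite dimensional weight spaces, and is a positive vertex algebra freely generated by lifts of a basis of $E^\perp$.

\subsection{Splitting a charge}

\begin{pro}\label{p:split}
Let $U=Y\otimes S(T)$ with $Y$ free. Let $q\in\wh U$ be a charge with symbol $\bar q_Y+q_T$, where $\bar q_Y\in\gr^2Y$ and $q_T\in\gr^2S(T)$. Suppose that $q_T$ makes $T$ acyclic. Then there are a gauge transformation $g$ and a charge $q_Y\in\wh Y$ with symbol $\bar q_Y$ such that
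$$g(q)\equiv q_Y+q_T\pmod{\partial\wh U}.$$
\end{pro}

\begin{proof}
The algebra $S(T)$ is graded by order. Write $\wh U/\partial=\wh Y/\partial\oplus L$, where $L$ is the completion of $(Y\otimes F^1S(T))/\partial$. Suppose that $q=q_Y+q_T+y$ with $y\in F^pL$, which holds for $p=3$.

We have $[q_T,q_T]=[q_Y,q_T]=0$ and $[y,y]\in F^{p+1}$. So the component of $[q,q]=0$ in $\gr^pL$ says that the symbol of $y$ is $d$-closed. By Lemma \ref{l:poin} it equals $dz$ for some $z\in\gr^pL$. Exponentiating a lift of $z$ increases $p$. In the limit $y=0$, and then $[q_Y,q_Y]=0$.
\end{proof}

\section{The BRST charge}\label{s:brst}

\subsection{Existence}\label{ss:exist}
Let $V$ be positive. For reasons of weight, $\omega$ vanishes on its generators. Let $D$ be the $\beta\gamma$-system with even fields $\beta^a,\gamma_a$ of weights $\Delta_a,1-\Delta_a$. By Proposition \ref{p:lift}, there is a homomorphism
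\begin{equation}\label{e:real}
\phi:V\to\wh D,\qquad\phi(W^a)\equiv-\beta^a\pmod{F^2}.
\end{equation}
Its commutant $V'$ is a positive vertex algebra, with generators $W'^a\equiv\beta^a$.

Put $U=V\otimes D\otimes\Lambda$ and $q_0=\sum_a\beta^ac_a$. By Lemma \ref{l:poin}, the cocycles of ghost number zero for $(q_0)_{(0)}$ in $\wh U$ form the algebra $V\oplus\cB$, where $\cB$ is the ideal of coboundaries. As $(q_0)_{(0)}$ respects the grading of $D\otimes\Lambda$ by order, $\gr\cB$ is the image of $d$ in ghost number zero.

The derivation $(\sum_aW^a\gamma_a)_{(0)}$ preserves the filtration and is nilpotent on each $\gr^pU$. Exponentiating it with a suitable sign gives an automorphism $s$ of $\wh U$. Its symbol sends $\beta^a$ to $\beta^a+W^a$ and fixes the other generators.

\begin{lemma}\label{l:closed}
There is a homomorphism $\phi_1:V\to V\oplus\cB$ with symbol $W^a\mapsto W^a-\beta^a$.
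\end{lemma}

\begin{proof}
We repeat the proof of Proposition \ref{p:lift}(1), maintaining the condition $\phi_1(W^a)\in W^a+\cB$. It holds at the outset, since $\beta^a\in\cB$. As $\cB$ is an ideal, the error $\nu$ takes values in $\gr\cB$, and we must find a primitive with values in $\gr\cB$.

The differentials $d$ and $d_\xi$ on $\cK/\partial$ anticommute. Let $P^j$ be the part of $\cK/\partial$ of ghost number $j$ in $\Lambda$. For $j<0$, Lemma \ref{l:poin} gives an exact sequence
$$0\to dP^{j-1}\to P^j\to dP^j\to0.$$
Since $P^j$ is $d_\xi$-exact in positive degrees, we obtain
$$H^2(dP^{-1},d_\xi)\simeq H^3(dP^{-2},d_\xi)\simeq H^4(dP^{-3},d_\xi)\simeq\cdots.$$
These isomorphisms preserve the order, and the degree in $\xi$ is at most the order. So all these groups vanish, as required.
\end{proof}

\begin{proof}[Proof of existence in Theorem \ref{t:brst}]
The homomorphisms $s\phi_1$ and $\phi$ from $V$ to $\wh U$ have the same symbol. By Proposition \ref{p:lift}(2), we have $gs\phi_1=\phi$ for a gauge transformation $g$. The charge $q=gs(q_0)$ has symbol $\sum_a(W^a+\beta^a)c_a$, and its zero mode kills $\phi(V)$.

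The commutant of $\phi(V)$ in $\wh U$ contains $A=V\otimes V'\otimes\Lambda$, and equals it by Proposition \ref{p:lift}(3). By part (4), we may change $q$ by a derivative so that it lies in $A$. Finally, $\partial$ is injective on $\gr U/\gr A$. Hence $A\cap\partial\wh U=\partial A$, and so $q_{(0)}q\in\partial A$.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of uniqueness in Theorem \ref{t:brst}]
Let $(V_i,q_i)$, $i=1,2$, be partners with generators $W_i^a$, and put $A_i=V\otimes V_i\otimes\Lambda$. We consider maps $\phi:V_1\to V_2$ with symbol $W_1^a\mapsto W_2^a$, extended to $A_1$ by the identity on the other factors. Suppose that $\phi$ is $p$-accurate and that
$$\phi(q_1)-q_2\in F^{p+2}A_2+\partial A_2.$$
This holds for $p=1$. Let $y\in\gr^{p+2}A_2/\partial$ be the class of this difference. Let $\nu$ be the error of $\phi$ in order $p$, and write $\nu_\lambda(W_1^a,W_1^b)=\sum_j\nu^{ab}_j\lambda^j/j!$.

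By Lemma \ref{l:acc}, only the quadratic part of $q_1$ contributes in order $p+2$ to the difference $\phi(q_1)_{(0)}\phi(q_1)-\phi(q_{1(0)}q_1)$. Moreover, $q_{1(0)}q_1=\partial z$ with $z$ of ghost number two, so $z\in F^2$ and $\phi(\partial z)\equiv\partial\phi(z)$ modulo $F^{p+4}$. As $q_2$ is a charge, we conclude that
\begin{equation}\label{e:obs}
\sum_{a,b,j}\nu_j^{ab}\,\frac{\partial^jc_a}{j!}\,c_b=2\,dy\qquad\text{in }\gr A_2/\partial.
\end{equation}
Here $db^a=W^a+W_2^a$, and $d$ kills the other generators. The substitution $b^a\mapsto0$, $W^a\mapsto-W_2^a$ kills the image of $d$ and fixes the left side of \eqref{e:obs}. So the left side is a total derivative. Since $\nu$ is skew-symmetric, taking the variational derivative with respect to $c_b$ gives $\nu=0$.

Thus $\phi$ is $(p+1)$-accurate and $dy=0$. By Lemma \ref{l:poin}, we may write $y=\sum_aP^ac_a+dz'$ with $P^a\in\gr^{p+1}V_2$ of weight $\Delta_a$. We remove $dz'$ by a gauge transformation of $q_2$. We remove $\sum_aP^ac_a$ by subtracting a lift of $P^a$ from $\phi(W_1^a)$. This keeps $\phi$ $(p+1)$-accurate, because $\gr V_2$ is commutative.

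We have increased $p$ by one. Since weight spaces are finite dimensional, for large $p$ the map $\phi$ is an isomorphism of vertex algebras and $\phi(q_1)\equiv q_2$ modulo $\partial A_2$.
\end{proof}

\subsection{The partner of a $\cW$-algebra}
We return to the notation of Subsection \ref{ss:w}. Choose a graded complement $T$ to $\fg^f$ in $\fg$. It contains $\fn$, and $\omega$ is nondegenerate on it.

\begin{theo}\label{t:dec}
There is an isomorphism $\wh\VV_\kappa\simeq(\cW_\kappa\otimes S(T))^\wedge$, whose symbol is the decomposition $\fg=\fg^f\oplus T$.
\end{theo}

\begin{proof}
Proposition \ref{p:lift} gives a homomorphism $S(T)\to\wh\VV_\kappa$, whose commutant $Y$ is positive with $\gr Y=S(\fg^f)$. The resulting homomorphism $Y\otimes S(T)\to\wh\VV_\kappa$ is bijective on associated graded spaces, hence after completion. Consequently
$$\wh C\simeq(Y\otimes S(T_C))^\wedge,\qquad T_C=\fn\oplus(T\oplus\fg_{1/2})\oplus\fn^*,$$
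where the three summands have ghost numbers $-1,0,1$.

The symbol $q_{T_C}$ of $q_{DS}$ lies in $S(T_C)$. Its differential is injective on $\fn$, and by duality maps onto $\fn^*$. Since $\dim T+\dim\fg_{1/2}=2\dim\fn$, the complex $T_C$ is acyclic. Apply Proposition \ref{p:split}. As $Y$ has ghost number zero, we find a gauge transformation $g$ with
\begin{equation}\label{e:ds}
g(q_{DS})\equiv q_{T_C}\pmod\partial.
\end{equation}
By Lemma \ref{l:poin}, $g$ identifies the cohomology of $\wh C$ with $Y$. The homomorphism $\cW_\kappa=H(C)\to H(\wh C)\simeq Y$ sends $W^a$ to an element with symbol $u^a$. It therefore carries a PBW basis to a PBW basis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:w}]
Consider $B=\VV_\kappa\otimes\VV_{\kappa'}\otimes\Lambda(\fg)$, where the generators of the second factor are shifted by $-f$ instead of $f$. Since $\kappa+\kappa'$ is minus the Killing form, the usual current
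$$q_\fg=\sum_i(u_i+u_i')c_i+(\text{cubic ghost term})$$
satisfies $q_{\fg(0)}q_\fg\in\partial B$. Here $u_i$ is a homogeneous basis of $\fg$ adapted to $\fg^f\oplus T$. The two shifts cancel, so $u_i+u_i'=\tilde u_i+\tilde u_i'$ and $q_\fg$ is a charge. By Theorem \ref{t:dec},
$$\wh B\simeq\big(\cW_\kappa\otimes\cW_{\kappa'}\otimes\Lambda(\fg^f)\otimes S(T_B)\big)^\wedge,\qquad T_B=T\oplus(T\oplus T)\oplus T^*.$$
The symbol of $q_\fg$ is $\sum_a(W^a+W'^a)c_a+q_{T_B}$, with $q_{T_B}\in S(T_B)$. The differential on $T_B$ is the diagonal embedding $T\to T\oplus T$ followed by its transpose, so $T_B$ is acyclic. Proposition \ref{p:split} gives a gauge transformation $g$ with
\begin{equation}\label{e:km}
g(q_\fg)\equiv q+q_{T_B}\pmod\partial.
\end{equation}
Here $q$ is a charge in $\cW_\kappa\otimes\cW_{\kappa'}\otimes\Lambda(\fg^f)$, an algebra which is already complete, and it has the symbol required by Definition \ref{d:partner}.
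\end{proof}

\section{Filtered modules and standard modules}\label{s:mod}

\subsection{Filtered modules}
Fix a pair $\sigma=(\delta,\tau)$ of real numbers with $0<\tau\leqslant\delta/2$. For $\Delta\in\frac12\Z$, let $\tau_\Delta$ be $\tau$, $\delta/2$ or $\delta-\tau$, according as $\Delta>\frac12$, $\Delta=\frac12$ or $\Delta<\frac12$. Then
\begin{equation}\label{e:tau}
\tau_\Delta\geqslant\tau,\qquad\tau_\Delta+\tau_{1-\Delta}=\delta,\qquad\tau_{\Delta+\Delta'}\leqslant\tau_\Delta+\tau_{\Delta'}.
\end{equation}
For $u$ of weight $\Delta$, define the \emph{degree} of the mode $u_n$ to be
$$K(u_n)=\delta\Delta-n.$$
By \eqref{e:comm}, a commutator of modes of degrees $K_1,K_2$ is a sum of modes of degree at most $K_1+K_2-\delta$.

Call $u_n$ \emph{annihilating} if $K(u_n)<\tau_\Delta$, and \emph{creating} if $K(u_n)>\tau_\Delta$. Call $\sigma$ \emph{generic} if $\delta\Delta-n\neq\tau_\Delta$ for all $\Delta\in\frac12\Z$ and $n\in\Z-\Delta$. This holds, for instance, if $\delta$ is irrational and $\tau=\delta/2$.

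\begin{defn}
Let $\sigma$ be generic and $U$ free. A \emph{$\sigma$-filtration} on a $U$-module is an increasing, exhaustive, right continuous filtration by finite dimensional spaces $G_p$, $p\in\mathbb R$, vanishing for $p<0$, such that for every letter $x$
$$xG_p\subset G_{p+K(x)}\ \text{ if $x$ is creating},\qquad xG_p\subset G_{p+K(x)-\delta}\ \text{ if $x$ is annihilating}.$$
\end{defn}

Such filtrations pass to subquotients, finite direct sums and external tensor products. Let $\OO_\sigma(U)$ be the category of modules which are sums of submodules admitting a $\sigma$-filtration.

\begin{lemma}\label{l:act}
On a $\sigma$-filtered module, the action of $U$ extends by continuity to $\wh U$. For homogeneous $u\in\wh U$, the following hold.
\begin{enumerate}
\item We have $u_nG_p\subset G_{p+K(u_n)}$.
\item If $u\in F^1$ and $u_n$ is annihilating, then $u_nG_p\subset G_{p+K(u_n)-\delta}$.
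\item If $u\in F^2$ has weight one, then $u_{(0)}G_p\subset G_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be a monomial with $k$ fields and $l$ derivatives. Then $u_n$ is a sum of words of length $k$ and degree $w=K(u_n)-l\delta$. This gives (1) for $u\in U$.

In (2) and (3), it suffices to show that when $l=0$ each such word contains an annihilating letter. Otherwise its degree exceeds $\sum_i\tau_{\Delta_i}$, where the $\Delta_i$ are the weights of the fields. By \eqref{e:tau}, this sum is at least $\tau_{\Delta(u)}$ in case (2). In case (3) we have $k\geqslant2$, so it is at least $\tau_{\Delta_1}+\tau_{1-\Delta_1}=\delta=K(u_{(0)})$. Both are contradictions.

For continuity, suppose that a word of degree $w$, with $k_a$ annihilating and $k_c$ creating letters, is nonzero on $G_p$. Then $k_a\delta\leqslant p+w$. Now commute the creating letters to the left. Each either arrives there, carrying away degree greater than $\tau$, or is absorbed in a commutator, which lowers the total degree by at least $\delta$. What remains on the right is a product of modes of total degree at most $w-k_c\tau$. By (1), we get $k_c\tau\leqslant p+w$.

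It follows that $u_nG_p=0$ unless $k+2l\leqslant2(p+K(u_n))/\tau$. So the action extends to $\wh U$. The module identities extend as well, since on $G_p$ the sums in them are finite, uniformly in each weight.
\end{proof}

We will use two consequences repeatedly. First, $\sigma$-filtered modules may be restricted along any homomorphism $U_1\to\wh U$. Second, a gauge transformation, or the automorphism $s$ of Subsection \ref{ss:exist}, is implemented on such a module by the operator $\exp(y_{(0)})$. This operator is defined on each finite dimensional space $G_p$, and it is natural in the module.

A \emph{cut} for $\sigma$ is a set $J$ of letters which contains every annihilating letter and no creating letter. For generic $\sigma$ there is exactly one, denoted $J_\sigma$.

\begin{lemma}\label{l:span}
Let $J$ be a cut and $v$ a vector killed by $J$. Order the letters outside $J$, and let $G_p$ be the span of the ordered words in them of degree at most $p$, applied to $v$. A word of degree $w$ sends $v$ into $G_w$, and into $G_{w-\delta}$ if it contains a letter of $J$.
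\end{lemma}

\begin{proof}
Straighten, placing the letters of $J$ last. Each commutator lowers the degree by at least $\delta$.
\end{proof}

Note that $G_p=\C v$ for $0\leqslant p<\tau$. For generic $\sigma$ we call $v$ a \emph{vacuum vector}, and $G$ is a $\sigma$-filtration on the submodule it generates. By Lemma \ref{l:act}(2), the notion of a vacuum vector depends only on the filtered algebra $\wh U$.

Let $\sigma$ be generic and $\omega$ nondegenerate on $T$. By \eqref{e:tau}, the annihilating and creating modes of $T$ span dual Lagrangian subspaces. So $S(T)$ has a Fock module $\cF_\sigma(T)$, freely generated from a vacuum vector by the creating modes, and graded by degree. If $T$ is odd, or has weight $\frac12$, this is the module $S(T)$ itself, with a suitable choice of generating vector. If a quadratic charge makes $T$ acyclic, then by the proof of Lemma \ref{l:poin} its cohomology on $\cF_\sigma(T)$ is the line spanned by the vacuum vector.

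\subsection{Standard modules}
Let $V$ be positive. A cut now contains the $W^a_n$ with $n>\delta\Delta_a-\tau$, and possibly some with $n=\delta\Delta_a-\tau$. In particular, its letters have positive index. Call two cuts $J$ and $J\sqcup\{x\}$ \emph{adjacent} if they are cuts for the same $\sigma$. In this case $K(x)=\tau$.

\begin{pro}\label{p:std}
Let $J$ be a cut for some $\sigma$.
\begin{enumerate}
\item For every generic $\sigma_1$ with $\delta_1\gg0$, there is an increasing chain of adjacent cuts from $J_{\sigma_1}$ to $J$.
\item There is a universal module $V_J$ generated by a vector $v_J$ killed by $J$. For any ordering of the letters outside $J$, the ordered words in them give a basis of $V_J$.
\item For adjacent cuts there is an exact sequence
\begin{equation}\label{e:ses}
0\to V_J\xrightarrow{\rho_x}V_J\to V_{J\sqcup\{x\}}\to0,\qquad\rho_x(v_J)=xv_J.
\end{equation}
\end{enumerate}
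\end{pro}

\begin{proof}
For (1), move linearly from $\sigma_1$ to $\sigma$. Each threshold $\delta\Delta_a-\tau$ decreases strictly, and we add the finitely many letters which cross it one at a time.

We next prove (2) for generic $\sigma$. Let $V$ act by \eqref{e:real} on the Fock module $\cF$ of $D$. Its vacuum vector $v$ is a vacuum vector for $V$. The space $\gr\cF$ is the polynomial ring on the creating letters of $D$. A creating letter $W^a_n$ acts on it as multiplication by $-\beta^a_n$ plus terms of polynomial degree at least two. These elements are algebraically independent, so the ordered words applied to $v$ are linearly independent.

If $v'$ is a vacuum vector in any module, then by Lemma \ref{l:span} the submodule generated by $(v,v')$ is spanned by ordered words. It therefore projects isomorphically onto the submodule generated by $v$. So the latter is universal.

Finally, suppose that (2) holds for $J$, and let $J\sqcup\{x\}$ be adjacent. For $y\in J$, Lemma \ref{l:span} gives $yxv_J\in G_{2\tau-\delta}\subset\C v_J$. Straightening preserves the sum of the indices in a word, and both $x$ and $y$ have positive index. Hence $yxv_J=0$, and $\rho_x$ is defined. Ordering $x$ last, we see that $\rho_x$ is injective and that its cokernel satisfies (2) for $J\sqcup\{x\}$. This proves (3), and (2) follows in general from (1).
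\end{proof}

Write $V_\sigma=V_{J_\sigma}$ for generic $\sigma$. By smoothness, a finitely generated module is a quotient of a finite sum of copies of $V_\sigma$, and hence admits a $\sigma$-filtration, whenever $\delta\gg0$. In particular, the abelian category $V\md^\heartsuit$ of all modules is a Grothendieck category.

\begin{defn}\label{d:cat}
Let $V\md^c$ be the thick dg-subcategory of the bounded derived category of $V\md^\heartsuit$ generated by the modules $V_\sigma$. Let $V\md$ be its ind-completion.
\end{defn}

By Proposition \ref{p:std}, any sequence of the $V_\sigma$ with $\delta\to\infty$ already generates. For $V=\VV_\kappa$ with its usual grading, the $V_\sigma$ are the modules induced from the trivial representations of $t^n\fg[[t]]$, $n\geqslant1$, so we recover the definition of \cite{FG}.

\section{Categorical Feigin--Fuchs duality}\label{s:dual}

Fix a positive $V$ and a partner $(V',q)$. For a letter $x=W^a_n$, write $x'=W'^a_n$, $b_x=b^a_n$ and $c_x=c_{a,-n}$. A cut $J$ for $V$ is thus also a cut for $V'$.

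Let $|J\rangle\in\Lambda$ span the line killed by the $b_x$ with $x\in J$ and the $c_x$ with $x\notin J$. Its ghost number $e_J$ is the number of letters $W^a_{(m)}\notin J$ with $m\geqslant0$. Put
$$\theta_J=v_J\otimes v'_J\otimes|J\rangle\in\langle V_J,V'_J\rangle.$$

\begin{lemma}\label{l:theta}
We have $Q\theta_J=0$. If $J\sqcup\{x\}$ is adjacent to $J$, then $Q(b_x\theta_J)=(x+x')\theta_J$.
\end{lemma}

\begin{proof}
The vector $\theta_J$ is killed by a cut for $A$, so Lemma \ref{l:span} applies. The quadratic part of $q$ contributes $\sum_y(y+y')c_y$ to $Q$, and each summand kills $\theta_J$.

Consider any other word in $Q$. If it comes from a monomial with a derivative, it has degree at most zero. If not, it has degree $\delta$ and at least three letters, one of them a mode of some $c_a$. It must then contain a letter of the cut, as otherwise its degree would be at least $(\delta-\tau)+2\tau$. So $Q\theta_J\in G_0=\C\theta_J$, and it vanishes by ghost number.

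Next, $Q(b_x\theta_J)=(Qb^a)_n\theta_J$, and $Qb^a\equiv W^a+W'^a$ modulo $F^2$. Consider a word contributed by the remainder. Either it has degree at most $\tau-\delta$, or it has degree $\tau$ and at least two letters, one of which must lie in the cut. In both cases it sends $\theta_J$ into $G_{\tau-\delta}=0$.
\end{proof}

For a $V$-module $N$, put $H^i_J(N)=H^{e_J+i}\langle N,V'_J\rangle$. These groups commute with filtered colimits and fit into long exact sequences. The cocycle $\theta_J$ defines a natural map
$$\alpha_J:\Hom(V_J,N)\to H^0_J(N).$$
We will show that the $H^i_J$ are the derived functors of $\Hom(V_J,-)$.

\subsection{Filtered coefficients}
In this subsection $\sigma$ is generic, $J=J_\sigma$, and $N$ is a $\sigma$-filtered $V$-module.

\begin{lemma}\label{l:neg}
We have $H^i_J(N)=0$ for $i<0$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:act}(3), the tensor product filtration on $X=\langle N,V'_J\rangle$ is by subcomplexes. The creating letters of $A$ supercommute on $\gr X$. Filter $\gr X$ further by the powers of the ideal $\mathfrak m$ which they generate. This filtration is finite in each degree.

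For a creating letter $u_n$, the operator $[Q,u_n]=(Qu)_n$ acts on $\gr X$ by an element of $\mathfrak m$ congruent to $(du)_n$ modulo $\mathfrak m^2$. So the second filtration is also by subcomplexes. Its associated graded has the form
$$\bar N\otimes\C[x']_{x\notin J}\otimes\bigwedge(b_x)_{x\notin J}\otimes\bigwedge(c_y)_{y\in J}\,|J\rangle,$$
where $\bar N$ is a module over $\C[x]_{x\notin J}$. It is generated by $\gr X/\mathfrak m\gr X$, which lies in ghost number $e_J$ and is therefore killed by the differential. So the differential is the Koszul differential $b_x\mapsto x+x'$. The elements $x+x'$ form a regular sequence, and hence there is no cohomology in ghost numbers below $e_J$.
\end{proof}

Let $\cF$ be the Fock module of $D$ for $\sigma$, with vacuum vector $v$.

\begin{lemma}\label{l:fock}
There are commuting actions of $V$ and $V'$ on $\cF$, through $\wh D$, with the following properties.
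\begin{enumerate}
\item The cohomology of $\langle N,\cF\rangle$ lies in ghost number $e_J$, and is isomorphic to $N$ as a $V$-module. This isomorphism restricts to $H(G_p\langle N,\cF\rangle)\simeq G_pN$. For a vacuum vector $n$, it sends the class of $n\otimes v\otimes|J\rangle$ to a nonzero multiple of $n$.
\item We have $H^i_J(\cF)=0$ for $i\neq0$, and $\alpha_J$ is surjective for $\cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a homomorphism $V'\to\wh D$ with symbol $W'^a\mapsto\beta^a$, and let $Y$ be its commutant. We use the notation of Subsection \ref{ss:exist}. The image of $q$ in $\wh U$ is a charge, and $s^{-1}(q)$ has symbol $q_0$. By Proposition \ref{p:split}, there is a gauge transformation $g$ such that $h=gs^{-1}$ carries $q$ to $q_0$ modulo $\partial$.

Since $q_{(0)}$ kills $Y$, we have $h(Y)\subset V\oplus\cB$. Projection to $V$ gives a homomorphism $Y\to V$ with symbol $-\beta^a\mapsto W^a$. This is an isomorphism, and we use it to let $V$ act on $\cF$.

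The automorphism $h$ is implemented by a filtered operator on $N\otimes\cF\otimes\Lambda$, which carries $Q$ to $(q_0)_{(0)}$. The cohomology of the latter is $N\otimes v\otimes|J\rangle$, compatibly with the filtration, and $\cB$ acts on it by zero. This gives the first two claims of (1). For the third, we may assume by naturality that $N=V_J$. Then $n\otimes v\otimes|J\rangle$ spans $G_0$, which the operator preserves.

For (2), note that $V'$ is the commutant of $Y$, by Proposition \ref{p:lift}(3). So we may repeat the argument with $V$ and $V'$ exchanged, and with the signs of $\beta$ and $\gamma$ reversed. We find that the cohomology of $\langle\cF,V'_J\rangle$ lies in ghost number $e_J$. As a module for $V'$ acting on $\cF$, it is $V'_J$ twisted by an automorphism of $V'$, and it is generated by the class of $v\otimes v'_J\otimes|J\rangle$. The map $\alpha_J$ is $V'$-linear and its image contains this class.
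\end{proof}

\begin{pro}\label{p:eff}
The map $\alpha_J$ is bijective for $N$. Moreover, $N$ embeds in a $\sigma$-filtered module $N_1$ with $H^i_J(N_1)=0$ for $i>0$.
\end{pro}

\begin{proof}
The vector $v$ defines a map $V'_J\to\cF$. By Lemma \ref{l:fock}(1), the composite of $\alpha_J$ with the induced map $H^0_J(N)\to N$ is injective. So $\alpha_J$ is injective.

Put $X=\langle N,\cF\rangle[e_J]$. This is a complex of $\sigma$-filtered $V$-modules, each of which is a direct sum of copies of $\cF$. Let $N_1=X^0/QX^{-1}$, with the quotient filtration. By Lemma \ref{l:fock}(1), $N_1$ contains $N$, and the complex
\begin{equation}\label{e:res}
\cdots\to X^{-1}\to X^0\to N_1\to0
\end{equation}
is exact on each $G_p$.

Apply $\langle-,V'_J\rangle$ to \eqref{e:res}. Each step of the tensor product filtration is a finite dimensional double complex with exact rows. So the total complex is acyclic, and $\langle X^{\leqslant0},V'_J\rangle\to\langle N_1,V'_J\rangle$ is a quasi-isomorphism.

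The source is the union of the subcomplexes given by $X^{-k}\to\cdots\to X^0$. By Lemma \ref{l:fock}(2), the term $X^{-k}$ contributes cohomology only in degree $e_J-k$. Hence $H^i_J(N_1)=0$ for $i>0$, and $H^0_J(X^0)\to H^0_J(N_1)$ is onto. It follows that $\alpha_J$ is surjective for $N_1$.

Finally, both $\Hom(V_J,-)$ and $H^0_J$ are left exact on $0\to N\to N_1\to N_1/N\to0$, the latter by Lemma \ref{l:neg}. Since $\alpha_J$ is bijective for $N_1$ and injective for $N_1/N$, it is bijective for $N$.
\end{proof}

\subsection{The Shapiro lemma}

\begin{theo}\label{t:shap}
For every cut $J$ and every bounded complex $N$ of $V$-modules, the cocycle $\theta_J$ induces an isomorphism
$$\RHom(V_J,N)\simeq\langle N,V'_J\rangle[e_J].$$
\end{theo}

\begin{proof}
For adjacent cuts $J_1$ and $J_2=J_1\sqcup\{x\}$ we have $e_{J_2}=e_{J_1}-1$. So the sequence \eqref{e:ses} for $V'$ gives, for every module, a long exact sequence
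\begin{equation}\label{e:les}
\cdots\to H^{i-1}_{J_1}\to H^i_{J_2}\to H^i_{J_1}\xrightarrow{\rho_{x'}}H^i_{J_1}\to\cdots.
\end{equation}
The vector $b_x\theta_{J_1}$ maps to a nonzero multiple of $\theta_{J_2}$. Lemma \ref{l:theta} therefore shows two things. The map $\alpha_{J_1}$ intertwines $-\rho_x^*$ with $\rho_{x'}$. Also, up to a nonzero scalar, the maps $\alpha$ intertwine the inclusion $\Hom(V_{J_2},-)\subset\Hom(V_{J_1},-)$ with $H^0_{J_2}\to H^0_{J_1}$.

Combining Lemma \ref{l:neg}, Proposition \ref{p:std}(1) and \eqref{e:les}, we see that $H^i_J$ vanishes for $i<0$ on finitely generated modules, and hence on all modules.

Now let $I$ be injective. For generic $\sigma$ with $\delta\gg0$, let $I_\sigma$ be its largest submodule in $\OO_\sigma(V)$. If $M\subset I_\sigma$ admits a $\sigma$-filtration, then the inclusion extends to the module $M_1$ of Proposition \ref{p:eff}, and the extension lands in $I_\sigma$. So the following holds for $J_1=J_\sigma$:
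\begin{itemize}
\item[$(*)$] $H^i_{J_1}(I_\sigma)=0$ for $i\neq0$, and $\alpha_{J_1}$ is bijective for $I_\sigma$.
\end{itemize}
For any cut $J_1\supset J_\sigma$ we have $\Hom(V_{J_1},I_\sigma)=\Hom(V_{J_1},I)$. By injectivity, $\rho_x^*$ is surjective on this space. So \eqref{e:les} carries $(*)$ from $J_1$ to $J_2$, and thus $(*)$ holds for $J$. Any finite subset of $I$ lies in $I_\sigma$ for $\delta\gg0$. We conclude that $\Hom(V_J,I)\to\langle I,V'_J\rangle[e_J]$ is a quasi-isomorphism.

Finally, choose a bounded below injective resolution $N\to I^\bullet$, and extend $\langle-,V'_J\rangle$ to complexes by direct sum totalization. A bounded below complex is the union of its canonical truncations. So this functor preserves quasi-isomorphisms of such complexes, and sends a complex in degrees $\geqslant k$ to one with cohomology in degrees $\geqslant k+e_J$. To check that $\Hom(V_J,I^\bullet)\to\langle I^\bullet,V'_J\rangle[e_J]$ is an isomorphism in a given degree, we may therefore discard all but finitely many terms of $I^\bullet$. The claim then follows from the preceding paragraph.
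\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dual}]
The complex \eqref{e:pair} is exact in each variable. It thus defines an exact functor
$$\Theta:V'\md^c\to\operatorname{Fun}(V\md^c,\operatorname{Vect}),\qquad N'\mapsto\langle-,N'\rangle.$$
By Theorem \ref{t:shap}, $\Theta(V'_J[e_J])$ is corepresented by $V_J$, with universal element $\theta_J$. By the Yoneda lemma, the map induced by $\Theta$ on morphisms out of $V'_J[e_J]$ is the map
$$\RHom(V'_J[e_J],N')\to\langle V_J,N'\rangle$$
defined by $\theta_J$. This is an isomorphism, by Theorem \ref{t:shap} with $V$ and $V'$ exchanged.

So $\Theta$ is fully faithful, and its image is the thick subcategory generated by the functors $\RHom(V_J,-)$. We obtain an equivalence
\begin{equation}\label{e:D}
\DD:V\md^{c,op}\simeq V'\md^c,\qquad\langle-,\DD N\rangle\simeq\RHom(N,-),\qquad\DD V_J\simeq V'_J[e_J].
\end{equation}
Passing to ind-completions, this says that the pairing is perfect.
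\end{proof}

\section{Drinfeld--Sokolov reduction and Verma modules}\label{s:app}

\subsection{A Skryabin equivalence}
Let $\sigma$ be generic. For $u\in\fg_j$, the letter $\tilde u_{(m)}$ of $\VV_\kappa$ is annihilating exactly when
$$m+(1+\delta)j>\tau_j.$$
Let $\fj_\sigma\subset\fg(\!(t)\!)$ be the closed span of the corresponding elements $ut^m$, and let $\psi=-\operatorname{Res}(f|\cdot)\,dt$. By \eqref{e:tau}, $\fj_\sigma$ is a pronilpotent subalgebra, the Kac--Moody cocycle vanishes on it, and $\psi$ is a character of it. It contains $\fn[[t]]$, and we put
$$d_\sigma=\dim\big(\fj_\sigma\cap\fn(\!(t)\!)\big)/\fn[[t]].$$
Call a smooth $\hat\fg_\kappa$-module \emph{$(\fj_\sigma,\psi)$-integrable} if it is a union of finite dimensional $\fj_\sigma$-submodules on which the operators $y-\psi(y)$, $y\in\fj_\sigma$, are nilpotent. Write $H^i_{DS}(M)$ for the cohomology of $M\otimes\Lambda(\fn)\otimes S(\fg_{1/2})$ with respect to $q_{DS}$.

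\begin{theo}\label{t:skry}
Let $M$ be a $(\fj_\sigma,\psi)$-integrable $\hat\fg_\kappa$-module.
\begin{enumerate}
\item We have $H^i_{DS}(M)=0$ for $i\neq-d_\sigma$. The functor $\Psi_\sigma=H_{DS}^{-d_\sigma}$ is an equivalence from the category of such modules to $\OO_\sigma(\cW_\kappa)$. It sends $\operatorname{ind}_{\fj_\sigma}^{\hat\fg_\kappa}\C_\psi$ to $(\cW_\kappa)_\sigma$.
\item Let $M'$ be a $(\fj_\sigma,-\psi)$-integrable $\hat\fg_{\kappa'}$-module, and form its reduction using $-f$. There is a natural quasi-isomorphism
$$\langle\Psi_\sigma M,\Psi_\sigma M'\rangle\to C^{\frac\infty2+*}(\hat\fg_{2\kappa_c},\fg[[t]],M\otimes M').$$
\end{enumerate}
\end{theo}

\begin{proof}
We first identify the integrable modules with $\OO_\sigma(\VV_\kappa)$. Annihilating letters lower a $\sigma$-filtration by more than $\tau$, which gives one inclusion.

For the other, assign the number $K(x)$ to a creating letter $x$, and $K(x)-\delta$ to an annihilating one. The commutator of two letters is a combination of letters of degree $K_1+K_2-\delta$ and of a constant, and the constant can be nonzero only if $K_1+K_2\geqslant\delta$. If both letters are annihilating, the commutator is a combination of annihilating letters. So straightening does not increase the sum of the assigned numbers. Given a vector $m$ in an integrable module, filter the submodule it generates by this sum. Only finitely many words in the annihilating letters are nonzero on $m$. Placing these letters last, we see that a shift of this filtration is a $\sigma$-filtration.

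By Theorem \ref{t:dec} and Lemma \ref{l:act}, we have $\OO_\sigma(\VV_\kappa)\simeq\OO_\sigma(\cW_\kappa\otimes S(T))$. On an object of this category, the annihilating modes of $T$ act locally nilpotently, and almost all of them kill any given vector. By the Stone--von Neumann theorem,
$$M\simeq N\otimes\cF_\sigma(T),$$
where $N$ is the subspace killed by these modes. Thus $M\mapsto N$ is an equivalence with $\OO_\sigma(\cW_\kappa)$. It matches vacuum vectors, and hence the modules which corepresent them.

The Drinfeld--Sokolov complex of $M$ is $N\otimes\cF_\sigma(T_C)$, where the vacuum vector of the second factor has ghost number $-d_\sigma$. By \eqref{e:ds}, a natural operator carries the differential to $(q_{T_C})_{(0)}$. So the cohomology is $N$, in degree $-d_\sigma$. The two actions of $\cW_\kappa$ agree, by the construction of the isomorphism $\cW_\kappa\simeq Y$ in Theorem \ref{t:dec}. This proves (1).

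Similarly, \eqref{e:km} identifies the complex $M\otimes M'\otimes\Lambda(\fg)$ with $\langle N,N'\rangle\otimes\cF_\sigma(T_B)$. The cohomology of the last factor is its vacuum line. The ghost number of this line is the number of creating letters $\tilde u_{(m)}$ of $T$ with $m\geqslant0$, minus the number of annihilating ones with $m<0$. These two sets are dual under $\omega$, so it is zero. This proves (2).
\end{proof}

\begin{re}\label{r:compare}
Let $f$ be principal, let $n\geqslant1$, and take $\sigma=(n-1+\epsilon,\epsilon/2)$ for a small irrational $\epsilon>0$. Then $\fj_\sigma$ is the Lie algebra of the $n$th adolescent Whittaker subgroup of \cite{R}. By Theorem \ref{t:skry}(1), the $(\cW_\kappa)_\sigma$ are Raskin's generators, so Definition \ref{d:cat} recovers his category. Theorem \ref{t:skry}(2) is the formula by which the pairing of \cite{D} is given on the $n$th step, including the shift by $2d_\sigma$. So the two pairings agree on each step. We have not checked that these identifications are compatible as $n$ varies.
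\end{re}

\subsection{Verma modules}
Let $V$ be positive. For small $\delta$, the cut $J_\sigma$ consists of all letters of positive index. Write $\MM$ for the corresponding standard module, which is graded by the sum of the indices. Let $Z$ be the opposite of its algebra of endomorphisms of degree zero. For integral weights, this is the Zhu algebra of $V$.

For a finite dimensional $Z$-module $X$, put $M(X)=\MM\otimes_ZX$. We call this a \emph{Verma module} when $X$ is simple. Define $\MM'$, $Z'$ and $M'(X)$ similarly for the partner $V'$. Put $e=\sum_a\lfloor\Delta_a\rfloor$, and let $r$ be the number of generators of integral weight.

\begin{theo}\label{t:verma}
There is an isomorphism $Z'\simeq Z^{op}$. For finite dimensional $X$, the module $M(X)$ is compact, and
$$\DD M(X)\simeq M'(X^\dagger)[e-r],\qquad X^\dagger=\Ext_Z^r(X,Z).$$
In particular, the full subcategories of Verma modules for $V$ and $V'$ are opposite to one another, as are the pretriangulated subcategories which they generate.
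\end{theo}

\begin{proof}
By \eqref{e:D} we have $\DD\MM\simeq\MM'[e]$. The induced anti-isomorphism of endomorphism algebras is the composite
$$\End(\MM)\simeq H^e\langle\MM,\MM'\rangle\simeq\End(\MM').$$
Both maps preserve the grading by indices, since $Q$ does. Hence $Z'\simeq Z^{op}$.

The algebra $Z$ identifies with the degree zero part of $\MM$. By Proposition \ref{p:std} and Lemma \ref{l:span}, $\MM$ is free over $Z$, and $Z$ is filtered with associated graded the polynomial ring on the $r$ letters of index zero. So $X$ has a finite resolution $P_\bullet$ by finitely generated projective modules. Comparison with the associated graded shows that $\Ext^i_Z(X,Z)$ vanishes for $i\neq r$ and is finite dimensional for $i=r$. By biduality, $X\mapsto X^\dagger$ is an exact anti-equivalence on finite dimensional modules, and so preserves simplicity.

Thus $M(X)\simeq\MM\otimes_ZP_\bullet$ is compact. Applying $\DD$ term by term gives
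$$\DD M(X)\simeq\MM'\otimes_{Z'}\Hom_Z(P_\bullet,Z)[e]\simeq M'(X^\dagger)[e-r].\qedhere$$
\end{proof}

For a principal $\cW$-algebra, $e-r$ is the number of positive roots, in agreement with \cite[\S9.2]{D}.

\subsection{The critical string}
Let $f$ be principal and $\kappa$ noncritical. The central charges of $\cW_\kappa$ and $\cW_{\kappa'}$ add up to $c_0=2\operatorname{rk}\fg+48\langle\rho,\check\rho\rangle$, cf.\ \cite[\S5.3]{D}.

\begin{cor}\label{c:crit}
If $\cW_\kappa$ has central charge $c_0$, then $\cW_\kappa\otimes\Lambda$ contains a charge with symbol $\sum_aW^ac_a$.
\end{cor}

\begin{proof}
The algebra $\cW_{\kappa'}$ has central charge zero and no fields of weight one, and its weight two space is spanned by the conformal vector. By \cite{Li1}, it has an invariant bilinear form which is nonzero on the vacuum. The conformal vector has norm zero, so it lies in the radical, which is a proper graded ideal. Hence $L_0$ acts by zero on the quotient, and the quotient is $\C$. Apply the homomorphism $\cW_{\kappa'}\to\C$ to the charge of Theorem \ref{t:w}.
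\end{proof}

\begin{thebibliography}{BLNW2}

\bibitem[Ad]{Ad} D.~Adamovi\'c, \emph{Realizations of simple affine vertex algebras and their modules: the cases $\widehat{sl(2)}$ and $\widehat{osp(1,2)}$}, Comm. Math. Phys. \textbf{366} (2019).

\bibitem[AG]{AG} S.~Arkhipov and D.~Gaitsgory, \emph{Localization and the long intertwining operator for representations of affine Kac--Moody algebras}, preprint.

\bibitem[AG2]{AG2} S.~Arkhipov and D.~Gaitsgory, \emph{Differential operators on the loop group via chiral algebras}, Int. Math. Res. Not. (2002).

\bibitem[ASY]{ASY} O.~Aharony, J.~Sonnenschein and S.~Yankielowicz, \emph{$G/G$ models and $W_N$ strings}, arXiv:hep-th/9206063.

\bibitem[BKV]{BKV} B.~Bakalov, V.~Kac and A.~Voronov, \emph{Cohomology of conformal algebras}, Comm. Math. Phys. \textbf{200} (1999).

\bibitem[BLNW]{BLNW} M.~Bershadsky, W.~Lerche, D.~Nemeschansky and N.~Warner, \emph{A BRST operator for non-critical $W$-strings}, arXiv:hep-th/9207067.

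\bibitem[BLNW2]{BLNW2} M.~Bershadsky, W.~Lerche, D.~Nemeschansky and N.~Warner, \emph{Extended $N=2$ superconformal structure of gravity and $W$-gravity coupled to matter}, Nuclear Phys. B \textbf{401} (1993).

\bibitem[BN]{BN} D.~Butson and S.~Nair, \emph{Inverse Hamiltonian reduction for affine $W$-algebras in type A}, arXiv:2508.18248.

\bibitem[D]{D} G.~Dhillon, \emph{Semi-infinite cohomology and the linkage principle for $\cW$-algebras}, arXiv:1905.06477.

\bibitem[DSK]{DSK} A.~De Sole and V.~Kac, \emph{Freely generated vertex algebras and non-linear Lie conformal algebras}, Comm. Math. Phys. \textbf{254} (2005).

\bibitem[Fe]{Fe} B.~Feigin, \emph{The semi-infinite homology of Kac--Moody and Virasoro Lie algebras}, Russian Math. Surveys \textbf{39} (1984).

\bibitem[FF]{FF} B.~Feigin and D.~Fuchs, \emph{Verma modules over the Virasoro algebra}, Lecture Notes in Math. \textbf{1060}, Springer, 1984.

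\bibitem[FG]{FG} E.~Frenkel and D.~Gaitsgory, \emph{$D$-modules on the affine flag variety and representations of affine Kac--Moody algebras}, Represent. Theory \textbf{13} (2009).

\bibitem[KRW]{KRW} V.~Kac, S.-S.~Roan and M.~Wakimoto, \emph{Quantum reduction for affine superalgebras}, Comm. Math. Phys. \textbf{241} (2003).

\bibitem[KW]{KW} V.~Kac and M.~Wakimoto, \emph{Quantum reduction and representation theory of superconformal algebras}, Adv. Math. \textbf{185} (2004), arXiv:math-ph/0304011.

\bibitem[Li1]{Li1} H.~Li, \emph{Symmetric invariant bilinear forms on vertex operator algebras}, J. Pure Appl. Algebra \textbf{96} (1994).

\bibitem[Li2]{Li2} H.~Li, \emph{Abelianizing vertex algebras}, Comm. Math. Phys. \textbf{259} (2005).

\bibitem[Lo]{Lo} I.~Losev, \emph{Quantized symplectic actions and $W$-algebras}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[MW]{MW} C.~M\oe glin and J.-L.~Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. \textbf{196} (1987).

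\bibitem[R]{R} S.~Raskin, \emph{$\cW$-algebras and Whittaker categories}, arXiv:1611.04937.

\bibitem[TM]{TM} J.~Thierry-Mieg, \emph{BRS-analysis of Zamolodchikov's spin 2 and 3 current algebra}, Phys. Lett. B \textbf{197} (1987).

\bibitem[V]{V} A.~Voronov, \emph{Semi-infinite homological algebra}, Invent. Math. \textbf{113} (1993).

\end{thebibliography}

\end{document}
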